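\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\CA}{\mathcal A}
\newcommand{\CG}{\mathcal G}
\newcommand{\CS}{\mathcal S}
\newcommand{\CT}{\mathcal T}
\newcommand{\CV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}

\title{Tight Lower Bounds for Mixed-Integer Formulations\\ of the Matching Polytope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
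\maketitle

\begin{abstract}
We prove that every polynomial-size mixed-integer formulation of the matching polytope of $K_n$, linear or semidefinite, has $\Omega(n)$ integer variables. This is optimal, since $n$ integer variables suffice. The best previous bound was $\Omega(n/\log n)$, due to Cevallos, Weltge and Zenklusen. Our bound holds even for formulations that only estimate the matching number of unweighted graphs within $\delta n$, for a small constant $\delta$ depending on the degree of the polynomial. The proof builds on the lopsided slack matrices that Sinha used to study approximations of the matching polytope. Lopsidedness makes odd sets of constant size hard, which allows us to use linearly many of them at once.
\end{abstract}

\section{Introduction}

A linear program that describes the matchings of $K_n$ must be exponentially large, even with auxiliary variables \cite{Rot17}. The same is now known for semidefinite programs \cite{Ope26}. With integrality constraints, small descriptions are easy to write, and the natural measure of their complexity is the number of integer variables.

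A \emph{mixed-integer semidefinite formulation} of size $m$ with $k$ integer variables consists of three affine maps $\CA,\sigma,\pi$ on some space $\R^r$. The values of $\CA$ are symmetric $m\times m$ matrices and those of $\sigma$ lie in $\R^k$. The feasible set is
\[ \Gamma=\{y\in\R^r \mid \CA(y)\succeq 0,\ \sigma(y)\in\Z^k\}. \]
The formulation is \emph{linear} if $\CA$ is diagonal, in which case $m$ counts inequalities. Equations are free, since we may parametrize their solutions. It is an \emph{exact} formulation of a polytope $P$ if $P=\conv\pi(\Gamma)$. The integer variables need not be binary or bounded.

Let $P_{MAT}(n)$ be the convex hull of the indicator vectors $\ind_M$ of the matchings of $K_n$. This polytope has an exact linear formulation of size $O(n^2)$ with $n$ integer variables (see \cite{CWZ18} and Appendix~\ref{sec:upper}). Hildebrand, Weismantel and Zenklusen \cite{HWZ17} studied how many are necessary at polynomial size and proved a bound of $\Omega(\sqrt{n/\log n})$. This was improved as follows.

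\begin{theorem}[\cite{CWZ18}]\label{thm:cwz}
For some constant $c>0$, every exact linear formulation of $P_{MAT}(n)$ of size at most $2^{cn}$ has $\Omega(n/\log n)$ integer variables.
\end{theorem}

The proof replaces the formulation by an approximate linear program that is larger by a factor $n^{O(k)}$, and this is the source of the logarithm. It left open whether a polynomial-size formulation can use $o(n)$ integer variables.

\subsection{Our Results}

We show that it cannot, even when the formulation is semidefinite and only approximate. Identify a graph $G$ on $[n]$ with its edge set, and let $\nu(G)$ be its matching number. A formulation for matchings has \emph{additive error at most} $\Delta$ if $\pi(\Gamma)$ contains $\ind_M$ for every matching $M$, and
\[ \langle \ind_G,\pi(y)\rangle\le \nu(G)+\Delta\qquad\text{for all graphs $G$ and all $y\in\Gamma$.} \]
Exact formulations of $P_{MAT}(n)$ have additive error $0$.

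\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that the following holds for all large $n$ and all $2\le C\le n^{1/101}$. No mixed-integer semidefinite formulation for matchings has size at most $n^C$, at most $cn/C^{24}$ integer variables, and additive error at most $cn/C^{12}$.
\end{theorem}

Taking $C$ constant settles the question above.

\begin{corollary}\label{cor:exact}
The least number of integer variables in a polynomial-size exact formulation of $P_{MAT}(n)$, linear or semidefinite, is $\Theta(n)$. The lower bound $\Omega(n)$ also holds for the perfect matching polytope of $K_{2n}$ and the traveling salesman polytope of $K_{6n}$.
\end{corollary}

For the second statement, note that $P_{MAT}(n)$ is a projection of the perfect matching polytope of $K_{2n}$, which is a projection of a face of the traveling salesman polytope of $K_{6n}$ \cite{Yan91}. Passing to a face or a projection increases neither $m$ nor $k$.

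To our knowledge, Theorem~\ref{thm:main} is new even for linear programs without integer variables.

\begin{corollary}\label{cor:lp}
There is a constant $\gamma_0>0$ such that, for large $n$ and $n^{-1/9}\le\gamma\le\gamma_0$, every linear or semidefinite program for matchings with additive error at most $\gamma n$ has size $n^{\Omega(\gamma^{-1/12})}$.
\end{corollary}

Keeping the odd set inequalities on $O(1/\gamma)$ vertices gives such a program of size $n^{O(1/\gamma)}$, so the exponent must be polynomial in $1/\gamma$. We have not optimized the numbers $12$ and $24$. Theorem~\ref{thm:main} improves on Theorem~\ref{thm:cwz} only when $C=o((\log n)^{1/24})$, and we do not know whether $\Omega(n)$ integer variables remain necessary at size $2^{cn}$.

\subsection{Other Related Work}

Braun and Pokutta \cite{BP15} extended the bound of Rothvo{\ss} \cite{Rot17} to $(1+O(1/n))$-approximations. Sinha \cite{Sin18} proved the tight bound $\binom{n}{\Omega(1/\eps)}$ for linear $(1+\eps)$-approximations, and our work starts from his idea. His objectives are supported on a single odd set, so the gap they exhibit is a constant and does not give Corollary~\ref{cor:lp}. Mathieu and Sinclair \cite{MS09} determined the gap of the Sherali--Adams hierarchy for matching. For stable set and knapsack, Schade, Sinha and Weltge \cite{SSW23} proved that $\Omega(n/\log^2 n)$ integer variables can be necessary.

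A second line of work turns lower bounds for hierarchies into lower bounds for all relaxations of constraint satisfaction problems \cite{CLRS13,LRS15,KMR17}. From Lee, Raghavendra and Steurer \cite{LRS15} we take the plan of testing a factorization against a hidden pseudo-distribution and approximating its factors by low-degree squares. Kothari and Lin \cite{KL26} recently obtained nearly exponential bounds in this framework. They repeatedly split a smoothed matrix-valued function into a square and a positive semidefinite remainder, and Claim~\ref{claim:split} follows the same scheme. We measure the remainder by entropy, so that each round gains a power of $n$ and the number of rounds does not grow with $n$. The bounds of \cite{LRS15,KL26} also pay for the norm of the pseudo-distribution, which for us is exponential in $n$. Claim~\ref{claim:square} avoids this cost.

\subsection{Organization}

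Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:slack} defines the slack matrix and states an upper and a lower bound on its rank. Section~\ref{sec:prelim} collects standard tools. Section~\ref{sec:lower} proves both bounds and derives Theorem~\ref{thm:main}, assuming one technical lemma, which is proved in Section~\ref{sec:mainlemma}.

\section{Overview of Techniques}\label{sec:overview}

\subsection{Removing the Integer Variables}

Fix a distribution on matchings, and let $z(M)\in\Z^k$ hold the integer variables of a feasible point representing $M$. After reweighting the distribution by a factor of at most $2^k$, the mean $z_0$ of $z(M)$ is integral. Fixing the integer variables to $z_0$ leaves a convex program. Duality then writes the slack matrix as a matrix of small semidefinite rank plus a linear function of $z(M)-z_0$.

The linear term can be negative. We halve the matchings $k$ times to obtain $2^k$ sets, on one of which the term has an almost non-negative expansion of length $k+1$. This gives a rectangle of density about $8^{-k}$ on which the slack matrix has rank at most $m+k+1$.

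By concentration of measure, a typical entry of the matrix is within distance about $\sqrt{kn}$ of this rectangle. To prove $k=\Omega(n)$, we therefore need a slack matrix whose rank stays large after $\delta n$ is added to its entries.

\subsection{Lopsided Slack Matrix}

One odd set creates a gap of at most $1/2$, so a linear gap requires $\Theta(n)$ odd sets of constant size. A lower bound of $2^{\Omega(s)}$ for odd sets of size $s$ is useless here. It forces $s=\Omega(\log n)$ and brings the logarithm back.

The key idea of \cite{Sin18} is that small odd sets are much harder than this. The slack matrix is lopsided: one side holds a few vertices, and the other holds a whole matching in which they are hidden. A term of a factorization loses only $O(\log m)$ bits of entropy, and the chain rule spreads this loss over many coordinates. As a result, the cost of an odd set is $n^{\Omega(s)}$.

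We use the same two ingredients. A matching is encoded as a list of $\Theta(n)$ independent random pairs, and each odd set occupies a constant number of positions in the list. The chain rule shows that, after averaging over part of the list, every factor is nearly a sum of squares of polynomials of degree about $\sqrt n$. A monomial of this degree meets some odd set in $p$ positions with probability only $n^{-\Omega(p)}$. On the other monomials, every odd set can pretend to have a perfect matching.

All the odd sets must pretend simultaneously, so we test against a product of $\Theta(n)$ signed measures. This needs errors smaller than $1/m$, which the main lemma of \cite{Sin18} does not provide. Lemma~\ref{lemma:main} takes its place.

\section{Slack Matrices and Semidefinite Rank}\label{sec:slack}

The \emph{semidefinite rank} of a non-negative matrix $A$ is the least $d$ such that $A_{xy}=\tr(f(x)g(y))$ for positive semidefinite $d\times d$ matrices $f(x)$ and $g(y)$. It is subadditive, it is at most the non-negative rank, and it is unchanged when rows or columns are repeated.

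\begin{theorem}\label{thm:rect}
Suppose a formulation for matchings has size $m$, has $k\ge1$ integer variables, and has additive error at most $\Delta$. Let $M$ be a random matching and $G$ a random graph with $\nu(G)\le\nu_0$ always, where $\nu_0+\Delta\le n$. Then there are sets $\CV$ and $\CG$ with
\[ \Pr[M\in\CV]\ge 4^{-k}/n,\qquad \Pr[G\in\CG]\ge2^{-k}, \]
such that the matrix $\nu_0+\Delta+1-|M\cap G|$ on $\CV\times\CG$ has semidefinite rank at most $m+k+1$.
\end{theorem}

\subsection*{Slack Matrix for the Matching Polytope}

Our odd sets are copies of the following graph. The lemma is a version of Grigoriev's lower bound for parity \cite{Gri01} in which the norm is controlled. It is proved in Appendix~\ref{sec:proofs}.

\begin{lemma}\label{lemma:block}
For every integer $p\ge 1$ there is a graph $H$ with an odd number $s=O(p^4)$ of vertices and $q=O(p^6)$ edges, and a real function $\lambda$ on the matchings $J$ of $H$, such that
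\[ \sum_J\lambda(J)=1,\qquad \sum_J\lambda(J)|J|=\frac s2,\qquad \Lambda:=\sum_J|\lambda(J)|\le 6p, \]
and $\sum_J\lambda(J)L(J)^2\ge0$ for every polynomial $L$ of degree at most $p$ in the edge indicators.
\end{lemma}

From now on $n$ is larger than an absolute constant and $8\le p\le n^{1/100}$. Set
\begin{equation}\label{eq:params}
N=\left\lfloor\frac{n}{8s}\right\rfloor,\qquad t=\left\lfloor\frac{N}{12000\,p^2q}\right\rfloor=\Omega\!\left(\frac{n}{p^{12}}\right),\qquad \nu_0=\frac{t(s-1)}2 .
\end{equation}

The rows are indexed by matchings. Let $\Omega=[n]\times[n]$. A coordinate of $x\in\Omega^N$ is \emph{isolated} if its two entries are distinct and occur in no other coordinate. The isolated coordinates form a matching $M(x)$. Our random matching is $M=M(x)$ for uniform $x$.

The columns are indexed by tuples $U=(U_1,\dots,U_t)$ of maps $U_j:V(H)\to[n]$, chosen uniformly and independently. Let $G_j$ be the image of $H$ under $U_j$ with loops discarded, and put
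\[ G_U=\bigcup_j G_j,\qquad W_U=\sum_j\ind_{G_j}. \]
Each $G_j$ has at most $s$ vertices, so $\nu(G_U)\le\nu_0$ and $\langle W_U,\ind_M\rangle\le\nu_0$. The slack matrix of the second inequality has large rank even after a linear shift, which may depend on the row and the column.

\begin{theorem}\label{thm:rank}
Let $a,b$ be real functions, and suppose that the matrix
\[ A_{MU}=a(M)+b(U)-\langle W_U,\ind_M\rangle \]
has entries in $[0,n^2]$ and semidefinite rank at most $n^{p/16-2}$. Then $\E\,a(M)+\E\,b(U)\ge\nu_0+t/5$.
\end{theorem}

\section{Notation and Preliminaries}\label{sec:prelim}

\subsection{Product Spaces}

Expectations over product spaces are uniform. For a matrix-valued function $F$ on $\Omega^{N'}$, let $\|F\|^2=\E\tr(F^TF)$. We use the Efron--Stein decomposition $F=\sum_{S\subseteq[N']}F_S$, where $F_S$ depends only on the coordinates in $S$ and has mean zero in each of them. The components are orthogonal.

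We write $F^{=\ell}$ and $F^{\le\ell}$ for the sums over $|S|=\ell$ and $|S|\le\ell$. The function has \emph{degree} at most $\ell$ if $F=F^{\le \ell}$. It is \emph{exchangeable} in a set of coordinates if permuting them leaves it unchanged. When no set is named, we mean all coordinates.

The next fact is a form of the blowing-up lemma. It follows by applying the bounded differences inequality \cite{McD89} to the distance from $\CS$.

\begin{prop}\label{prop:blow}
If $\CS$ is a non-empty subset of a product of $r$ finite sets, then the expected Hamming distance from a random point to $\CS$ is at most $\sqrt{(r/2)\ln(1/\Pr[\CS])}$.
\end{prop}

\subsection{Positive Semidefinite Matrices}

\begin{prop}[{\cite{BDP15}; \cite[Corollary 6.8]{FGPRT15}}]\label{prop:scale}
A matrix with entries in $[0,B]$ and semidefinite rank $d$ has a factorization with $0\preceq f\preceq I$ and $0\preceq g\preceq dB\cdot I$.
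\end{prop}

\begin{prop}\label{prop:klein}
If $X,Y\succeq0$ and the range of $X$ lies in that of $Y$, then
\[ \tr\big((\sqrt X-\sqrt Y)^2\big)\le \tr\big(X(\ln X-\ln Y)\big)-\tr X+\tr Y. \]
\end{prop}
\begin{proof}
Expand both sides in eigenbases $(u_i)$ of $X$ and $(v_j)$ of $Y$. Each side becomes the sum of the corresponding scalar expressions, weighted by $\langle u_i,v_j\rangle^2$. The scalar inequality follows from $\ln(y/x)\le2(\sqrt{y/x}-1)$.
\end{proof}

\subsection{Integer Means and Halving}

Both lemmas below are proved in Appendix~\ref{sec:proofs}. The first restates the existence of integer centerpoints \cite{BO17}.

\begin{lemma}\label{lemma:center}
Let $\mu$ be a distribution on a finite set and $z$ a map from this set to $\Z^k$. Then there is a distribution $\rho\le2^k\mu$ with $\E_\rho z\in\Z^k$.
\end{lemma}

The second is a variant of the Yao--Yao partition \cite{YY85} whose center is the mean. Such partitions were used to find large homogeneous rectangles in \cite{APPRS05}.

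\begin{lemma}\label{lemma:halve}
Let $\rho$ be a distribution on a finite set, let $z$ map this set to $\R^k$ with $\E_\rho z=0$, and let $0<\eps\le1/2$. There are at most $2^k$ subsets $\CV_i$ of the support of $\rho$, each of measure at least $\eps2^{1-k}$ and each carrying $k$ non-negative functions $h_{i1},\dots,h_{ik}$, with the following property. Whenever $\langle\theta,z\rangle\le B$ on the support of $\rho$, there is an $i$ such that, on $\CV_i$, the function $\langle\theta,z\rangle+2\eps B$ is a non-negative combination of $1,h_{i1},\dots,h_{ik}$.
\end{lemma}

\section{Lower Bounds for Mixed-Integer Formulations}\label{sec:lower}

We begin with the main technical lemma. Orient the edges of $H$, and identify the first $tq$ coordinates of $\Omega^N$ with $[t]\times E(H)$. We call $\{j\}\times E(H)$ the $j$th \emph{block}.

Let $J=(J_1,\dots,J_t)$ be a tuple of matchings of $H$ and let $y\in\Omega^N$. Define $x(U,J,y)$ by overwriting coordinate $(j,uv)$ of $y$ with $(U_j(u),U_j(v))$ whenever $uv\in J_j$. The edges of a matching are disjoint, so
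\begin{equation}\label{eq:uniform}
\text{for every fixed $J$, the point $x(U,J,y)$ is uniform when $U$ and $y$ are.}
\end{equation}
Write $\lambda(J)=\prod_j\lambda(J_j)$ and
\[ Tf(U)=\sum_J\lambda(J)\,\E_y f(x(U,J,y)). \]
The same formula defines $Tf$ for functions on $\Omega^{N'}$ with $N'\ge tq$. It depends only on the conditional expectation of $f$ given the first $tq$ coordinates.

\begin{lemma}\label{lemma:main}
Let $f$ be an exchangeable function on $\Omega^N$ and $g$ a function of $U$. Suppose both take $d\times d$ matrix values between $0$ and $I$ in the semidefinite order. Then
\[ \E_U\tr\big(g(U)\,Tf(U)\big)\ge-d\,n^{2-p/8}. \]
\end{lemma}

The proof is deferred to Section~\ref{sec:mainlemma}.

\subsection{Semidefinite Rank of the Matching Slack Matrix}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
For a matrix $A$ with our rows and columns, define
\[ \mathcal E(A)=\sum_J\lambda(J)\,\E_{U,y}\,A_{M(x(U,J,y)),\,U}. \]
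Take a factorization of the given $A$ as in Proposition~\ref{prop:scale}. The function $x\mapsto f(M(x))$ is exchangeable, so Lemma~\ref{lemma:main} gives
\[ \mathcal E(A)\ge-dn^2\cdot d\,n^{2-p/8}\ge-1 . \]

We now evaluate $\mathcal E(A)$ directly. By \eqref{eq:uniform} and $\sum_J\lambda(J)=1$, the terms $a$ and $b$ contribute $\E a$ and $\E b$. The remaining term is $-\sum_j|G_j\cap M|$.

Fix $j$. For any fixed $J$, the coordinates outside block $j$ are uniform and independent of $U_j$ and of block $j$. Hence the expectation of $|G_j\cap M|$ depends only on $J_j$, and the other factors of $\lambda(J)$ sum to $1$. There are two kinds of edges in $G_j\cap M$.
\begin{itemize}
\item Each of the $|J_j|$ overwritten coordinates of block $j$ contributes one edge if it is isolated. By \eqref{eq:uniform}, this has probability $(1-1/n)(1-2/n)^{2N-2}\ge1-4N/n$, the same for all $J_j$.
\item Every other coordinate is uniform and independent of $U_j$, so it is an edge of $G_j$ with probability at most $2q/n^2$.
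\end{itemize}
By Lemma~\ref{lemma:block} and \eqref{eq:params},
\[ \mathcal E(|G_j\cap M|)\ge\frac s2\Big(1-\frac{4N}n\Big)-\frac{2\Lambda qN}{n^2}\ge\frac{s-1}2+0.24 . \]
Therefore $-1\le\E a+\E b-\nu_0-0.24\,t$. Since $t\ge25$, the theorem follows.
\end{proof}

\subsection{Rectangles of Small Rank}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
For each matching $M$ choose $y_M\in\Gamma$ with $\pi(y_M)=\ind_M$, and let $z(M)=\sigma(y_M)$. Let $\mu$ be the law of $M$. Lemma~\ref{lemma:center} gives $\rho\le2^k\mu$ with $z_0=\E_\rho z\in\Z^k$. Put $y_0=\E_\rho y_M$, so that $\CA(y_0)\succeq0$ and $\sigma(y_0)=z_0$.

Let $K$ be the kernel of $\CA(y_0)$, and let $\mathcal L$ be the affine space of all $y$ such that $\CA(y)$ vanishes on $K$. It contains $y_M$ for each $M$ in the support of $\rho$. On $\mathcal L$ we may replace $\CA$ by its restriction to $K^\perp$, which is positive definite at $y_0$.

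Fix a graph $G$ with $\nu(G)\le \nu_0$. The program
\[ \sup\{\langle\ind_G,\pi(y)\rangle \mid y\in\mathcal L,\ \CA(y)\succeq0,\ \sigma(y)=z_0\} \]
is strictly feasible. Its feasible points lie in $\Gamma$, so its value is at most $\nu_0+\Delta$. Strong duality gives $c_G\ge0$, $B_G\succeq0$ and $\theta_G\in\R^k$ such that, for all $M$ in the support of $\rho$,
\begin{equation}\label{eq:dual}
\nu_0+\Delta-|M\cap G|=c_G+\tr(B_G\,\CA(y_M))+\langle\theta_G,z(M)-z_0\rangle .
\end{equation}
In particular, $\langle\theta_G,z(M)-z_0\rangle\le n$.

Apply Lemma~\ref{lemma:halve} to $z-z_0$ with $\eps=1/(2n)$ and $B=n$. This assigns an index $i$ to every $G$. Let $\CG$ be the set of graphs assigned to the most likely index $i$, and let $\CV=\CV_i$. Then $\Pr[G\in\CG]\ge2^{-k}$ and $\mu(\CV)\ge2^{-k}\eps2^{1-k}=4^{-k}/n$. On $\CV\times\CG$, the matrix $c_G+\langle\theta_G,z(M)-z_0\rangle+1$ has non-negative rank at most $k+1$. The trace term in \eqref{eq:dual} has semidefinite rank at most $m$.
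\end{proof}

\subsection{Number of Integer Variables}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose such a formulation exists, and set $p=\lceil40C\rceil$ and $\Delta=cn/C^{12}$. By padding $\sigma$ with zeros, assume $k=\lfloor cn/C^{24}\rfloor\ge1$. Apply Theorem~\ref{thm:rect} to $M(x)$ and $G_U$, obtaining $\CV$ and $\CG$.

For each matching $M$, choose $M'\in\CV$ minimizing $|M\setminus M'|$. For each $U$, choose $U'$ with $G':=G_{U'}\in\CG$ that differs from $U$ in as few of the $t$ maps as possible. Let $w=W_U-\ind_{G'}$, with positive and negative parts $w^+$ and $w^-$. Define
\[ a(M)=|M\setminus M'|,\qquad b(U)=\nu_0+\Delta+1+\sum_ew_e^+ . \]
The matrix $A$ of Theorem~\ref{thm:rank} then satisfies
\begin{align*}
A_{MU}={}&\big(\nu_0+\Delta+1-|M'\cap G'|\big)\\
&+\sum_e\big(\ind_{M\setminus M'}(e)(1-\ind_{G'}(e))+\ind_{M'\setminus M}(e)\ind_{G'}(e)\big)\\
&+\sum_e\big((1-\ind_M(e))\,w_e^++\ind_M(e)\,w_e^-\big).
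\end{align*}
The first line has semidefinite rank at most $m+k+1$. Each of the other two has non-negative rank at most $n^2$. So $A$ has semidefinite rank at most $n^{C+1}\le n^{p/16-2}$, and its entries lie in $[0,n^2]$. Theorem~\ref{thm:rank} gives
\begin{equation}\label{eq:final}
t/5\le\Delta+1+\E\,a+\E\sum_ew_e^+ .
\end{equation}

Changing one coordinate of $x$ removes at most three edges from $M(x)$. By Proposition~\ref{prop:blow},
\[ \E\,a\le3\sqrt{(N/2)(k\ln4+\ln n)}\le\sqrt{n(k+\ln n)} . \]
Next, $\sum_ew_e^+\le\sum_{j<j'}|G_j\cap G_{j'}|+|G_U\setminus G'|$. The first term has expectation at most $(tq/n)^2\le1$. The second is at most $q$ times the distance from $U$ to $U'$. Proposition~\ref{prop:blow} now gives
\[ \E\sum_ew_e^+\le1+q\sqrt{tk} . \]
Recall that $t=\Omega(n/C^{12})$ and $q=O(C^6)$. The right side of \eqref{eq:final} is thus at most $O(\sqrt c)\,t+O(\sqrt{n\ln n})$. Since $t=\Omega(n^{0.88})$, this is a contradiction when $c$ is small enough.
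\end{proof}

Corollary~\ref{cor:lp} follows by taking $k=0$ and $C=(c/\gamma)^{1/12}$.

\section{Proof of Main Technical Lemma (Lemma~\ref{lemma:main})}\label{sec:mainlemma}

Fix $g$ and write $\CT(f)=\E_U\tr(g(U)\,Tf(U))$. Set $D=\lceil\sqrt n\rceil$ and $\ell_0=10pD$. All functions below take $d\times d$ matrix values, unless we say otherwise.

The first claim splits $f$ into squares and a small remainder. We call a function \emph{admissible} if it is exchangeable in an initial segment of at least $N/2$ coordinates.

\begin{claim}\label{claim:split}
There are admissible functions $\Phi_1,\dots,\Phi_p$, and an exchangeable function $f_p$ of at least $N/2$ coordinates, such that
\[ Tf=\sum_{i=1}^pT(\Phi_i^T\Phi_i)+Tf_p . \]
They satisfy $\|f_p\|^2\le3d\,n^{-p/4}$, $\|\Phi_i\|^2\le d$, and $\|\Phi_i^{=\ell}\|^2\le d\,e^{-\ell/(40p)}$ for all $\ell\ge\ell_0$.
\end{claim}

The other two claims handle the remainder and the squares.

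\begin{claim}\label{claim:norm}
If $F$ is an exchangeable function of at least $N/2$ coordinates, then $|\CT(F)|\le\sqrt d\,\|F\|$.
\end{claim}

\begin{claim}\label{claim:square}
Let $\Phi$ and $\Psi$ be admissible functions of degree at most $\ell$, where $\ell\ge1$.
\begin{itemize}
\item[(a)] $|\CT(\Phi^T\Psi)|\le e^{\ell/(160p)}\,\|\Phi\|\,\|\Psi\|$.
\item[(b)] If $\ell\le\ell_0$, then $\CT(\Phi^T\Phi)\ge-n^{1-p/8}\|\Phi\|^2$.
\end{itemize}
\end{claim}

We first deduce the lemma. For $\Phi=\Phi_i$, telescoping gives
\[ \Phi^T\Phi=(\Phi^{\le\ell_0})^T\Phi^{\le\ell_0}+\sum_{\ell>\ell_0}\Big((\Phi^{=\ell})^T\Phi^{\le\ell}+(\Phi^{\le\ell-1})^T\Phi^{=\ell}\Big). \]
All the truncations are admissible, so Claims~\ref{claim:split} and~\ref{claim:square} imply
\[ \CT(\Phi^T\Phi)\ge-d\,n^{1-p/8}-2d\sum_{\ell>\ell_0}e^{-\ell/(160p)}\ge-d\,n^{1-p/8}-320\,pd\,e^{-D/16}\ge-2d\,n^{1-p/8}. \]
Claim~\ref{claim:norm} gives $|\CT(f_p)|\le2d\,n^{-p/8}$. Adding these bounds yields $\CT(f)\ge-d\,n^{2-p/8}$, which is Lemma~\ref{lemma:main}. It remains to prove the claims.

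\begin{proof}[Proof of Claim~\ref{claim:split}]
Let $h=\lfloor N/(4p)\rfloor\ge N/(5p)$. Starting from $f_0=f$, we construct exchangeable functions $f_i$ of $N_i\ge N-2hi$ coordinates with $0\preceq f_i\preceq I$. For $i\le p$ we have $N_i\ge N/2\ge tq$. Write $\mu_i=\E\tr f_i$.

Given $f_i$, let $c_r$ be its conditional expectation given the first $r$ coordinates, and let $E_r=\E\tr(c_r\ln c_r)$. By Proposition~\ref{prop:klein} and the tower property,
\[ \|\sqrt{c_r}-\sqrt{c_{r-1}}\|^2\le E_r-E_{r-1}. \]
We have $E_{N_i}\le0$. Applying $-x\ln x\le Lx+e^{-L}$ with $L=n^{1/4}$ to the eigenvalues of $c_0$ gives
\[ -E_0\le\xi:=n^{1/4}\mu_i+d\,e^{-n^{1/4}} . \]
The increments $E_r-E_{r-1}$ are non-negative and sum to at most $\xi$. Hence some $r$ with $N_i-h<r\le N_i$ has increment at most $\xi/h$.

Put $F=\sqrt{c_r}$, an exchangeable function of $r$ coordinates. The sum $\sum_{S\ni r}\|F_S\|^2$ is the squared distance from $F$ to the functions that ignore coordinate $r$, so it is at most $\xi/h$. By exchangeability, the same bound holds for each coordinate. Let $Z$ be the last $h$ of the $r$ coordinates and let $N_{i+1}=r-h$. Then
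\begin{equation}\label{eq:influence}
\sum_S|S\cap Z|\,\|F_S\|^2\le\xi .
\end{equation}
Define
\[ \Phi_{i+1}=\sum_{|S\cap Z|\le D}F_S,\qquad f_{i+1}=\E_Z\big[(F-\Phi_{i+1})^T(F-\Phi_{i+1})\big], \]
where $\E_Z$ averages over the coordinates in $Z$. Both functions are exchangeable in the first $N_{i+1}$ coordinates. Components with different $S\cap Z$ are orthogonal under $\E_Z$ for every setting of the other coordinates. Therefore
\[ c_{N_{i+1}}=\E_Z[F^TF]=\E_Z[\Phi_{i+1}^T\Phi_{i+1}]+f_{i+1}. \]
This shows that $0\preceq f_{i+1}\preceq I$ and that $Tf_i=T(\Phi_{i+1}^T\Phi_{i+1})+Tf_{i+1}$.

By \eqref{eq:influence}, $\mu_{i+1}\le\xi/D\le n^{-1/4}\mu_i+d\,e^{-n^{1/4}}$. Since $\mu_0\le d$, after $p$ rounds
\[ \|f_p\|^2\le\mu_p\le d\,n^{-p/4}+2d\,e^{-n^{1/4}}\le3d\,n^{-p/4}. \]

Finally, $\|\Phi_{i+1}\|^2\le\|F\|^2\le d$. By exchangeability,
\[ \|\Phi_{i+1}^{=\ell}\|^2=\|F^{=\ell}\|^2\cdot\Pr[\,|S\cap Z|\le D\,] \]
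for a random $\ell$-subset $S$ of $[r]$. The variable $|S\cap Z|$ is hypergeometric with mean at least $\ell/(5p)$, which is at least $2D$ when $\ell\ge\ell_0$. The Chernoff bound holds for such variables \cite{Hoe63} and bounds the probability by $e^{-\ell/(40p)}$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:norm}]
Since $\tr(g^2)\le d$, it suffices to show that $\|TF\|\le\|F\|$, and we may do so for scalar $F$. Let $F$ have $N'$ coordinates. The operator $T$ averages out all but the first $tq$ of them and then applies the same operator $K$ to each block.

By \eqref{eq:uniform}, $K$ is a combination, with coefficients $\lambda(J_j)$, of contractions that preserve means and constants. So $K$ fixes constants, and it maps mean-zero functions to mean-zero functions with norm at most $\Lambda$. Group the components $F_S$ according to the set of blocks that $S$ meets. Different groups have orthogonal images, and a set $S$ meets at most $|S|$ blocks. Using exchangeability and \eqref{eq:params},
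\[ \|TF\|^2\le\sum_{S\subseteq[tq]}\Lambda^{2|S|}\|F_S\|^2\le\sum_\ell\Big(\frac{\Lambda^2tq}{N'}\Big)^{\ell}\|F^{=\ell}\|^2\le\|F\|^2. \qedhere \]
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:square}]
We start with a single block, so that $J$ is one matching of $H$. Let $V$ be the space of pairs $(L,R)$ of real functions of $J$ in which $L$ is a polynomial of degree less than $p$. For a parameter $\eta\in(0,1]$, let $\alpha$ and $\beta$ be the symmetric bilinear forms on $V$ whose quadratic forms are
\[ \sum_J\lambda(J)\big(L(J)+R(J)\big)^2\qquad\text{and}\qquad\sum_J|\lambda(J)|\Big(\eta L(J)^2+\frac2\eta R(J)^2\Big). \]
The form $\beta$ is positive semidefinite. So is $\alpha+\beta$, by Lemma~\ref{lemma:block} and the inequality $2|LR|+R^2\le\eta L^2+2R^2/\eta$.

Split a scalar function $\phi$ on $\Omega^q$ as $\phi^{\lo}+\phi^{\hi}$, according to whether $|S|<p$ or $|S|\ge p$. For a fixed map $u:V(H)\to[n]$ and fixed $y\in\Omega^q$, let
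\[ \hat\phi=\big(J\mapsto\phi^{\lo}(x(u,J,y)),\ \ J\mapsto\phi^{\hi}(x(u,J,y))\big). \]
Coordinate $e$ of $x(u,J,y)$ depends on $J$ only through whether $e\in J$, so $\hat\phi\in V$. Averaging over $u$ and $y$, and using \eqref{eq:uniform}, gives
\begin{equation}\label{eq:avg}
\E\,\alpha(\hat\phi,\hat\psi)=\langle\phi,\psi\rangle,\qquad
\E\,\beta(\hat\phi,\hat\psi)=\Lambda\eta\,\langle\phi^{\lo},\psi^{\lo}\rangle+\frac{2\Lambda}\eta\langle\phi^{\hi},\psi^{\hi}\rangle .
\end{equation}

Now take all $t$ blocks. Expand $\alpha^{\otimes t}=((\alpha+\beta)-\beta)^{\otimes t}$ and collect the terms by sign. This gives positive semidefinite forms $P^+$ and $P^-$ on $V^{\otimes t}$ with
\[ P^+-P^-=\alpha^{\otimes t},\qquad P^++P^-=(\alpha+2\beta)^{\otimes t}. \]
Apply the map $\phi\mapsto\hat\phi$ in every block to each entry of $\Phi$, keeping the coordinates outside the blocks at their values in $y$. We obtain vectors $\hat\Phi_{ab}\in V^{\otimes t}$ that depend on $U$ and $y$. Define
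\[ P_g^\pm(\Phi,\Psi)=\E_{U,y}\sum_{a,b,b'}g(U)_{bb'}\,P^\pm(\hat\Phi_{ab},\hat\Psi_{ab'}). \]
Then $\CT(\Phi^T\Psi)=P_g^+(\Phi,\Psi)-P_g^-(\Phi,\Psi)$. Since $0\preceq g\preceq I$, the forms $P_g^\pm$ and $P_I^\pm-P_g^\pm$ are positive semidefinite.

The blocks are independent, so \eqref{eq:avg} tensorizes to
\[ (P_I^+-P_I^-)(\Phi,\Phi)=\|\Phi\|^2,\qquad (P_I^++P_I^-)(\Phi,\Phi)=\sum_S\omega(S)\|\Phi_S\|^2 . \]
Here $\omega(S)$ is a product over the blocks. A block contributes $1+4\Lambda/\eta$ if it is \emph{heavy}, meaning that it contains at least $p$ elements of $S$. It contributes $1+2\Lambda\eta$ otherwise.

Let $\kappa=2q\ell/N$. We claim that, for a choice of $\eta$ depending only on $\kappa$ and $p$,
\begin{equation}\label{eq:weight}
\sum_S\omega(S)\|\Phi_S\|^2\le\exp\big(6\Lambda t\min(\kappa,\kappa^{p/2})\big)\,\|\Phi\|^2 .
\end{equation}
If $\kappa>1$, take $\eta=1$ and use $\omega(S)\le(1+4\Lambda)^t$.

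If $\kappa\le1$, take $\eta=\kappa^{p/2}$. Because $\Phi$ is admissible, we may replace $\omega(S)$ by its average under a random permutation of an initial segment of at least $N/2$ coordinates. For $|S|\le\ell$, any $i$ given blocks are then all heavy with probability at most $\binom qp^i(2\ell/N)^{pi}\le\kappa^{pi}$. Hence the average of $\omega(S)$ is at most
\[ (1+2\Lambda\eta)^t\sum_{i=0}^t\binom ti\Big(\frac{4\Lambda\kappa^p}\eta\Big)^i\le\exp(6\Lambda t\kappa^{p/2}), \]
which proves \eqref{eq:weight}. The same bound holds for $\Psi$.

By \eqref{eq:params}, $6\Lambda t\kappa\le\ell/(160p)$. Part (a) now follows from \eqref{eq:weight} and the Cauchy--Schwarz inequality for $P_g^+$ and $P_g^-$.

For part (b), $\ell\le\ell_0$ gives $\kappa=O(p^{11}/\sqrt n)\le n^{-1/4}$. Thus $\zeta:=6\Lambda t\kappa^{p/2}\le n^{1-p/8}\le1$, and
\[ \CT(\Phi^T\Phi)\ge-P_I^-(\Phi,\Phi)\ge-\tfrac12(e^\zeta-1)\|\Phi\|^2\ge-\zeta\|\Phi\|^2 . \qedhere \]
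\end{proof}

\appendix

\section{A Formulation with $n$ Integer Variables}\label{sec:upper}

Take a variable $x_{uv}\ge0$ for each ordered pair of distinct vertices, and integer variables $z_1,\dots,z_n$. Impose $\sum_vx_{uv}\le z_u$ and $\sum_vx_{vu}\le1-z_u$ for every $u$, and give the edge $\{u,v\}$ the value $x_{uv}+x_{vu}$. The constraints force $z\in\{0,1\}^n$. For fixed $z$ they describe the matching polytope of a complete bipartite graph. Every matching lies in one of these graphs, so the formulation is exact.

\section{Proofs of Preliminary Lemmas}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lemma:block}]
The graph comes from the standard encoding of Tseitin formulas by matchings, and the positivity argument is that of \cite{Gri01}. Interpolating at squares to keep the norm small follows \cite{Spa08}.

Let $w=(4p+1)^2$. The graph $H$ has a clique $C_u=\{(u,v)\mid v\in[w],\ v\ne u\}$ for each $u\in[w]$, with one extra vertex added to $C_1$. For each edge $uv$ of $K_w$, it also has a \emph{link} joining $(u,v)$ to $(v,u)$. So $s=w(w-1)+1$ is odd and $q\le w^3$.

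A vector $z\in\mathbb F_2^{E(K_w)}$ defines a matching $J(z)$. Take the links with $z_{uv}=1$, and pair up the remaining vertices of each clique in a fixed order. Let $O(z)$ be the set of cliques in which a vertex is left over, so that $|J(z)|=(s-|O(z)|)/2$. Every odd subset of $[w]$ equals $O(z)$ on exactly one coset of the cycle space. For odd $v\le w$, let $\mu_v$ be the distribution that picks a uniform $v$-subset of $[w]$ and then a uniform $z$ from its coset.

For $S\subseteq E(K_w)$, let $\chi_S(z)=(-1)^{\sum_{e\in S}z_e}$. Then $\E_{\mu_v}\chi_S=0$ unless $S$ is a cut $\delta(X)$. In that case $\chi_S(z)=\epsilon_X(-1)^{|X\cap O(z)|}$, where $\epsilon_X=-1$ if $1\in X$ and $\epsilon_X=1$ otherwise. Expanding $\prod_{u\in X}(1-2\cdot\ind_{u\in O(z)})$ shows that $\E_{\mu_v}\chi_{\delta(X)}$ is a polynomial in $v$ of degree at most $|X|$, with value $\epsilon_X$ at $v=0$.

For $0\le i\le2p$, put $v_i=(2i+1)^2$ and $\gamma_i=\prod_{j\ne i}(1-v_i/v_j)^{-1}$. By Lagrange interpolation, $\sum_i\gamma_iQ(v_i)=Q(0)$ for all polynomials $Q$ of degree at most $2p$. Let $\tilde\mu=\sum_i\gamma_i\mu_{v_i}$, and let $\lambda$ be its image under $z\mapsto J(z)$. Taking $Q(v)=1$ and $Q(v)=(s-v)/2$ gives the two equalities in the lemma.

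The product formula for $\cos(\pi x/2)$ gives $\prod_{b\ne a}|1-a^2/b^2|=\pi a/4$, where $a$ and $b$ range over odd positive integers. Omitting factors with $b>a$ only increases the product. Hence $|\gamma_i|\le4/(\pi(2i+1))$, and $\Lambda\le6p$.

Each edge indicator of $J(z)$ depends only on the entries of $z$ at one vertex of $K_w$. A polynomial of degree at most $p$ is therefore a combination of characters $\chi_S$ in which $S$ has a vertex cover of size at most $p$. Let $S$ and $S'$ be two such sets. If $S\triangle S'$ is not a cut, then $\tilde\mu(\chi_S\chi_{S'})=0$. Otherwise write $S\triangle S'=\delta(X)$ with $|X|<w/2$. A vertex cover of $\delta(X)$ contains $X$ or its complement, so $|X|\le2p$ and $\tilde\mu(\chi_S\chi_{S'})=\epsilon_X$.

Group the sets $S$ by their coset modulo the cuts. In each group fix $S_0$, and write $S\triangle S_0=\delta(X_S)$ with $|X_S|\le2p$. Since $|X_S\triangle X_{S'}|\le4p<w/2$, we get $\tilde\mu(\chi_S\chi_{S'})=\epsilon_{X_S}\epsilon_{X_{S'}}$ within a group. The matrix of these values is thus block diagonal with positive semidefinite blocks, which proves the last assertion.
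\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:center}]
Doignon's theorem \cite{Doi73} states that a finite family of convex sets in $\R^k$ has a common integer point if every $2^k$ of its members do. Apply it to the sets $\conv z(\CS)$ with $\mu(\CS)>1-2^{-k}$. Any $2^k$ such sets $\CS$ intersect, so all the convex hulls contain a common point $z_0\in\Z^k$.

The means $\E_\rho z$ with $\rho\le2^k\mu$ form a compact convex set. If this set misses $z_0$, then some $\theta$ satisfies $\langle\theta,\E_\rho z\rangle<\langle\theta,z_0\rangle$ for all such $\rho$. Let $\CS$ be the set on which $\langle\theta,z\rangle<\langle\theta,z_0\rangle$. As $z_0\notin\conv z(\CS)$, the complement of $\CS$ has measure at least $2^{-k}$. Conditioning $\mu$ on this complement contradicts the choice of $\theta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemma:halve}]
We use induction on $k$. Note that $B\ge0$, since $z$ has mean zero.

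For $k=1$, let $z_+$ be the largest value of $z$ with $\rho(z\ge z_+)\ge\eps$. Take the set $\{z\ge z_+\}$ with the function $z-z_+$. Suppose $\theta\ge0$. If $\theta z_+<0$, then
\[ 0=\E_\rho\,\theta z\le\eps B+(1-\eps)\theta z_+ . \]
So $\theta z_+\ge-2\eps B$ in every case, and $\theta z+2\eps B=\theta(z-z_+)+(\theta z_++2\eps B)$ is the required combination. A second set, defined in the same way from $-z$, handles $\theta\le0$.

Let $k\ge2$. The unit vectors $a$ with $\rho(\langle a,z\rangle>0)>1/2$ form an open set that is disjoint from its negative. The sphere is connected, so some $a$ lies in neither set. By dividing the mass on $a^\perp$, we can write $\rho=(\rho_++\rho_-)/2$, where $\pm\langle a,z\rangle\ge0$ on the support of $\rho_\pm$. Let $v=\E_{\rho_+}z=-\E_{\rho_-}z$. If $\langle a,v\rangle=0$, then $z$ lies in $a^\perp$ on the support of $\rho$, and induction applies directly.

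Otherwise, put $\tau=\langle a,z\rangle/\langle a,v\rangle$ and $z'=z-\tau v\in a^\perp$. The map $z'$ has mean zero under both $\rho_+$ and $\rho_-$. Apply the induction hypothesis to $z'$ under each of them, and add $|\tau|$ to the functions on each resulting set. This gives at most $2^k$ sets, each of $\rho$-measure at least $\eps2^{1-k}$.

Given $\theta$, choose the sign with $\pm\langle\theta,v\rangle\ge0$. On the support of $\rho_\pm$,
\[ \langle\theta,z\rangle=|\langle\theta,v\rangle|\,|\tau|+\langle\theta,z'\rangle . \]
In particular $\langle\theta,z'\rangle\le B$ there, and the induction hypothesis supplies the required set.
\end{proof}

\end{document}
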